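# Rational connectedness is equivalent to positive real bisectional curvature

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that a compact complex manifold containing a smooth rational curve with ample normal bundle carries a Hermitian metric of positive real bisectional curvature. In particular, every rationally connected projective manifold carries a Hermitian metric of positive holomorphic sectional curvature. This is a Hermitian converse, in all dimensions, to Yau's conjecture on positive holomorphic sectional curvature. It follows that positive real bisectional curvature characterizes rational connectedness among compact Kähler manifolds. It also follows that every finitely presented group is the fundamental group of a compact complex threefold of positive real bisectional curvature.

## 1. Introduction

Let $R$ be the Chern curvature of a Hermitian metric. Following Yang and Zheng [YZ], the metric has *positive real bisectional curvature* ($\mathrm{RBC}>0$) if
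$$\sum_{i,j}R_{i\bar ij\bar j}\,c_ic_j>0$$
for every unitary frame and all $c_i\ge0$, not all zero. This implies positive holomorphic sectional curvature ($\mathrm{HSC}>0$). For Kähler metrics the two conditions are equivalent.

Yau asked whether a compact Kähler manifold with $\mathrm{HSC}>0$ is projective and rationally connected [Y1, Problem 47]. He also asked how this condition relates to rationality, and whether it survives blowing up [Y2, Problem 67].

**Previous results.** The passage from curvature to rational curves is well understood. Heier and Wong [HW] answered the first question for projective manifolds, and Yang [Ya] answered it in general. Lin and Ren [LR] extended this to Chern–Kähler-like metrics by showing that such metrics are Kähler when $\mathrm{HSC}>0$. They also found a metric with $\mathrm{RBC}>0$ on a Hopf surface, disproving the conjecture of [YZ] that $\mathrm{RBC}>0$ forces simple connectedness.

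Much less was known in the opposite direction. Apart from homogeneous spaces, the main constructions of metrics with $\mathrm{HSC}>0$ are the following.

- Kähler metrics on Hirzebruch surfaces (Hitchin [Hi]), and on projective bundles over bases with $\mathrm{HSC}>0$ (Alvarez, Heier and Zheng [AHZ]).
- Hermitian metrics on fibrations whose base and fibres already have $\mathrm{HSC}>0$ (Chaturvedi and Heier [CH]).
- Kähler metrics on iterated point blow-ups of projective toric manifolds, which include all rational surfaces (Zhang [Zh]).

To our knowledge, no irrational projective example was known.

For an arbitrary rationally connected manifold, Li, Zhang and Zhang [LZZ] constructed a metric of positive mean curvature on the tangent bundle. Qing, Sun and Zhou [QSZ] constructed a uniformly RC-positive one. These conditions require the curvature endomorphism $R(v,\bar v)$ to be positive on average over $v$, or for one direction $v$ at each point. They do not give positive holomorphic sectional curvature.

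**New results.** All manifolds are connected.

**Theorem A.** *Let $X$ be a compact complex manifold containing a smoothly embedded rational curve with ample normal bundle. Then $X$ carries a Hermitian metric with $\mathrm{RBC}>0$.*

**Theorem B.** *A compact Kähler manifold is projective and rationally connected if and only if it carries a Hermitian metric with $\mathrm{RBC}>0$. In particular, every rationally connected projective manifold carries a Hermitian metric with $\mathrm{HSC}>0$.*

The "if" direction follows from [Ya]. The existence statement is new.

**Corollary C.** *The following manifolds carry Hermitian metrics with $\mathrm{RBC}>0$, and hence with $\mathrm{HSC}>0$.*

1. *Every Fano manifold, including irrational ones such as smooth cubic threefolds.*
2. *Every projective manifold birational to a compact Kähler manifold with $\mathrm{HSC}>0$. This includes blow-ups along arbitrary submanifolds.*
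3. *The twistor space of every compact anti-self-dual four-manifold. Consequently, every finitely presented group is the fundamental group of a compact complex threefold with $\mathrm{RBC}>0$.*

Our metrics are in general not Kähler. We do not decide whether Kähler metrics with $\mathrm{HSC}>0$ exist on all rationally connected manifolds.

**Method.** We add oscillating off-diagonal terms to a metric, in the spirit of Nash's corrugations [Na]. As in the Hopf example of [LR], they create positive curvature at second order. A corrugation gains positivity in one direction and loses some in another, and anisotropy of the metric makes the loss small. With $n-1$ corrugations and a steep conformal factor, one positive Levi eigenvalue is then enough. This handles the complement of the rational curve (Sections 3 and 5).

A conformal factor cannot be steep everywhere on a compact manifold. Section 4 shows that, on the normal bundle of the curve, one can start from a smooth metric and reach arbitrarily steep conformal factors while keeping the curvature positive.

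## 2. Corrugations

Let $n\ge2$ be the dimension and put $m=n-1$. Tangent vectors have type $(1,0)$. For a Hermitian form $\gamma$, write $\gamma(v)=\gamma(v,\bar v)$. The Levi form of a real function $u$ is $Lu=(\partial_i\partial_{\bar j}u)$.

For a $(1,0)$-form $a$, the symbol $|a|^2$ denotes the Hermitian form $v\mapsto|a(v)|^2$. Its norm in the metric $g$ under discussion is $\|a\|$, and $\hat a=a/\|a\|$.

Put $R^h(v,w)=R^h(v,\bar v,w,\bar w)$, where $v$ is the direction of differentiation. The letter $A$ denotes a finite family $(v_i)$ of vectors at one point, not all zero, and
$$\gamma(A)=\sum_i\gamma(v_i),\qquad R^h(A)=\sum_{i,j}R^h(v_i,v_j).$$
Diagonalizing $\sum v_i\otimes\bar v_i$ shows that $\mathrm{RBC}>0$ means $R^h(A)>0$ for all $A$. We then call $h$ *positive*. We often use
$$R^{e^Wh}(A)=e^W\big(R^h(A)-LW(A)\,h(A)\big),\qquad |a|^2(A)\le\|a\|^2g(A).\tag{2.1}$$

Let $q=5n^2$. Fix smooth $1$-periodic real functions $f_1,\dots,f_q$ with pairwise disjoint supports, with $f_\nu(0)=0$ and $\int_0^1(f_\nu')^2=1$. Let $\tilde f_\nu$ be the periodic function with $\tilde f_\nu''=(f_\nu')^2-1$ and $\tilde f_\nu(0)=0$.

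Let $g$ be a Hermitian metric with Chern connection $\nabla$. For $0\le j<m$ and $1\le\nu\le q$, take real functions $\Psi_j$ and $(1,0)$-forms $a_{j\nu},b_{j\nu}$. The form $b_{j\nu}$ need only be defined near $\operatorname{supp}a_{j\nu}$. Set
$$h[\Psi]=g+\sum_{j,\nu}\Big(f_\nu(\Psi_j)\,(a_{j\nu}\otimes\bar b_{j\nu}+b_{j\nu}\otimes\bar a_{j\nu})+\tfrac18\tilde f_\nu(\Psi_j)\,a_{j\nu}\otimes\bar a_{j\nu}\Big).\tag{2.2}$$
The terms with a given $j$ form the $j$-th *layer*. A layer vanishes where its phase $\Psi_j$ vanishes.

Let $B$ be a semipositive Hermitian form. Call a section $a$ of the cotangent bundle *$(\epsilon,B)$-bounded* if
$$\|a\|\le\epsilon,\qquad \|\nabla_va\|^2,\ \|\nabla_{\bar v}a\|^2\le\epsilon^2B(v),\qquad \|(\nabla^{1,0}\bar\partial a)(v,\bar v)\|\le\epsilon B(v).$$

**Lemma 2.1.** *There are constants $\epsilon_*,C_0>0$, depending only on $n$, with the following property. Fix a point $x$, and consider only the pairs $(j,\nu)$ with $x\in\operatorname{supp}a_{j\nu}$. Suppose that for each $j$ there are $\epsilon\le\epsilon_*$ and semipositive forms $B,P,\mu$, all depending on $j$, such that at $x$:*

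1. *$a_{j\nu}$ is $(\epsilon,B)$-bounded and $b_{j\nu}$ is $(2,B)$-bounded;*
2. *$|b_{j\nu}|^2\le P$, and both $|\nabla_vb_{j\nu}(w)|^2$ and $|\nabla_{\bar v}b_{j\nu}(w)|^2$ are at most $B(v)P(w)+\mu(v)g(w)$;*
3. *$\|\sum c_jb_{j\nu(j)}\|^2\ge\frac12\sum|c_j|^2$ whenever at most one $\nu(j)$ is chosen for each $j$.*

*Then $h=h[\Psi]$ satisfies $g/2\le h\le2g$ at $x$, and*
$$R^h(v,w)\ge R^g(v,w)+\sum_j\Big(\tfrac1{16}|\partial\Psi_j(v)|^2\sum_\nu|a_{j\nu}(w)|^2-C_0E_j(v,w)\Big),$$
*where*
$$E_j(v,w)=|\partial\Psi_j(v)|^2P(w)+|L\Psi_j(v)|\Big(\epsilon\sqrt{P(w)g(w)}+\epsilon^2g(w)\Big)+\big(\epsilon B(v)+\mu(v)\big)g(w).$$

*Proof.* The bounds on $h$ hold for small $\epsilon_*$. Put $k=h-g$. Extend $w$ with constant coefficients in a holomorphic frame that is normal for $g$ at $x$. Then
$$R^h(v,w)=R^g(v,w)-L\big(k(w)\big)(v)+\|(\nabla_vk)(w,\cdot)\|_h^2.\tag{2.3}$$
Write $z_j=|\partial\Psi_j(v)|$. Below, $B$ and $\mu$ are evaluated on $v$, while $P$ and $g$ are evaluated on $w$.

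We have $(\nabla_vk)(w,\cdot)=Z+Z'$, where
$$Z=\sum_{j,\nu}\partial\Psi_j(v)f_\nu'(\Psi_j)a_{j\nu}(w)\,\bar b_{j\nu},\qquad
\|Z'\|^2\le C\sum_j\epsilon^2\Big(z_j^2P+z_j^2\sum_\nu|a_{j\nu}(w)|^2+Bg\Big).$$
For each $j$, at most one $f_\nu'(\Psi_j)$ is nonzero. By (3), the last term of (2.3) is therefore at least
$$\tfrac14\|Z\|^2-\tfrac12\|Z'\|^2\ \ge\ \tfrac18\sum_{j,\nu}z_j^2f_\nu'(\Psi_j)^2|a_{j\nu}(w)|^2-\tfrac12\|Z'\|^2 .$$
The terms of $-L(k(w))(v)$ containing $\tilde f_\nu''$ are $-\frac18\sum z_j^2\big((f_\nu')^2-1\big)|a_{j\nu}(w)|^2$. These two contributions add up to at least
$$\tfrac18\sum_{j,\nu}z_j^2|a_{j\nu}(w)|^2-\tfrac12\|Z'\|^2.$$

To estimate the other terms, drop the indices and put $p=2\operatorname{Re}\big(a(w)\overline{b(w)}\big)$ and $\tilde p=|a(w)|^2$. By (1) and (2),
$$|p|\le2|a(w)|\sqrt P,\qquad|\partial p(v)|\le C\big(\epsilon\sqrt{BPg}+|a(w)|\sqrt{\mu g}\big),\qquad|Lp(v)|\le C\epsilon Bg,$$
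$$\tilde p\le\epsilon^2g,\qquad|\partial\tilde p(v)|\le C\epsilon|a(w)|\sqrt{Bg},\qquad|L\tilde p(v)|\le C\epsilon^2Bg.$$
The remaining terms of $L(f(\Psi)p)(v)$ and $L(\tilde f(\Psi)\tilde p)(v)$ are bounded by a constant times
$$z^2|p|+|L\Psi(v)|(|p|+\tilde p)+z\big(|\partial p(v)|+|\partial\tilde p(v)|\big)+|Lp(v)|+|L\tilde p(v)|.$$
By Young's inequality they contribute at most $\frac1{32}z^2|a(w)|^2+CE_j$. For small $\epsilon_*$, the term $\frac12\|Z'\|^2$ is bounded by the sum of the same expressions. ∎

We write $E_j(A)$ for the sum of $E_j(v,w)$ over all $v,w$ in $A$. From now on $\tau=g(A)$, and $\tilde\tau$ denotes an arbitrary number in $[\tau/2,2\tau]$, such as $h(A)$.

## 3. Patterns

A *scaffold* on a complex $n$-manifold consists of triples $(\psi_j,\sigma_j,F_j)$ for $0\le j<m$. Here $\psi_j$ is a smooth real function, $F_j$ is a closed set, and $\sigma_j$ is a smooth $[0,1]$-valued function supported in the interior of $F_j$. We put $\zeta_j=\partial\psi_j$. We require that at each point $x$ the forms $\zeta_j$ with $x\in F_j$ are linearly independent.

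A *pattern* consists of a scaffold and the following data:

- a real function $\varphi$, a Hermitian metric $g$, and constants $\varepsilon_j>0$;
- smooth functions $\alpha_j$ with values in $[0,\pi/2]$, supported in the interior of $F_j$ and equal to $\pi/2$ on $\operatorname{supp}\sigma_j$;
- $(1,0)$-forms $a_{j\nu}$ supported in $\operatorname{supp}\sigma_j$, with $\|a_{j\nu}\|\le\epsilon_*$;
- nowhere vanishing $(1,0)$-forms $\theta_{j\nu}$ defined near $\operatorname{supp}a_{j\nu}$.

We impose the following near-orthogonality condition.

**(O)** At each $x$, the unit forms $\hat\zeta_i$ with $x\in F_i$ have inner products of modulus at most $1/(2n)$ with one another, and with every $\hat\theta_{j\nu}$ for which $x\in\operatorname{supp}a_{j\nu}$.

Define $b_{j\nu}=b^{(j)}$ by the recursion
$$b^{(0)}=\hat\theta_{j\nu},\qquad b^{(i+1)}=\cos\alpha_i\;b^{(i)}+\sin\alpha_i\;\hat\zeta_i .$$
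Suppose the layers $j_1<j_2<\cdots$ are present at $x$. Then $b_{j_1\nu}$ involves only $\hat\theta_{j_1\nu}$ and the $\hat\zeta_i$ with $i<j_1$. Next, $b_{j_2\nu'}$ involves only the $\hat\zeta_i$ with $j_1\le i<j_2$, and so on. Each coefficient vector has length one. Hence (O) implies $\|b_{j\nu}\|\le2$ and hypothesis (3) of Lemma 2.1.

Let $P_j$ denote semipositive forms with $P_j\ge|b_{j\nu}|^2$ on $\operatorname{supp}a_{j\nu}$. They need not be continuous, and we take $P_j=0$ off $\operatorname{supp}\sigma_j$. Where all the $\theta_{j\nu}$ are proportional to a single form $\theta$, we use
$$P_j=|\hat\theta|^2+\sum_{i<j,\ x\in F_i}|\hat\zeta_i|^2\quad\text{on }\operatorname{supp}\sigma_j.\tag{3.1}$$
Elsewhere we replace $|\hat\theta|^2$ by the sum of the $|\hat\theta_{j\nu}|^2$ that are present.

The main condition on a pattern is that, for some $c>0$ and all $A$ and $\tilde\tau$,
$$L\varphi(A)\,\tilde\tau+\sum_j\varepsilon_j^{-2}|\zeta_j|^2(A)\Big(\tfrac1{16}\sum_\nu|a_{j\nu}|^2(A)-C_0P_j(A)\Big)\ge c\tau^2.\tag{H}$$
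By (2.1), it follows from these two inequalities together:
$$\sum_\nu|a_{j\nu}|^2\ge32\,\varepsilon_j^2\sigma_j^2\,g\quad\text{for all }j,\tag{F}$$
$$L\varphi+\sum_j\sigma_j^2|\zeta_j|^2-2C_0\sum_j\varepsilon_j^{-2}\|\zeta_j\|^2P_j\ge2c\,g.\tag{G}$$

A *metric of speed $S$* for the pattern is a positive constant multiple of $e^{-S^2\varphi}h[\Psi]$, where $\Psi_j=S\psi_j/\varepsilon_j+c_j$ and the $c_j$ are arbitrary constants.

**Lemma 3.1.** *Suppose a pattern satisfies (H). Suppose also that, for some constant $C$, on $\operatorname{supp}a_{j\nu}$ the form $a_{j\nu}$ is $(\epsilon_*,Cg)$-bounded, $b_{j\nu}$ is $(2,Cg)$-bounded, and $-Cg\le L\psi_j\le Cg$. Then for all large $S$, every metric of speed $S$ is positive.*

*Proof.* Apply Lemma 2.1 with $B=Cg$, $\mu=4Cg$ and $P=P_j$. It gives
$$R^h(A)+S^2L\varphi(A)h(A)\ge(cS^2-C'S-C')\tau^2+R^g(A).$$
The curvature of $g$ is bounded in all our applications, and we include this bound among the hypotheses on $C$. The result follows from (2.1). ∎

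## 4. The construction on the normal bundle

### 4.1. Notation and statement

Let $N$ be the total space of $\bigoplus_{i=1}^m\mathcal O(d_i)$ over $\mathbb P^1$, where all $d_i\ge1$. It is the quotient of $(\mathbb C^2\setminus0)\times\mathbb C^m$ by $(Z,w)\sim(tZ,(t^{d_i}w_i))$. Let $N^\times$ be the complement of the zero section.

The group $\mathbb C^*$ acts by $D_t(Z,w)=(Z,(t^{d_i}w_i))$, with generator $\xi=\sum d_iw_i\,\partial/\partial w_i$. "Invariant" refers to this action. The quotient $N^\times/\mathbb C^*$ is compact.

Define $\rho_0(w)$ and $\lambda_i(w)$ by
$$\lambda_i=|w_i|^2e^{-d_i\rho_0},\qquad\sum_i\lambda_i=1,$$
and put
$$\rho=\rho_0-\log|Z|^2,\qquad\zeta=\partial\rho,\qquad\omega=L\log|Z|^2,\qquad\eta=L\rho_0,\qquad\beta=\omega+\eta .$$
We set $\rho=-\infty$ on the zero section. Then $\rho\circ D_t=\rho+\log|t|^2$, $\zeta(\xi)=1$ and $L\rho=\eta-\omega$.

With $\varpi_i=e^{-d_i\rho_0}|dw_i-d_iw_i\partial\rho_0|^2$ we have
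$$L\lambda_i=\varpi_i-d_i\lambda_i\eta,\qquad|\partial\lambda_i|^2=\lambda_i\varpi_i.\tag{4.1}$$
Summing over $i$ gives $\eta=\sum\varpi_i/\sum d_i\lambda_i\ge0$. Thus $\beta$ has kernel $\mathbb C\xi$, and $\beta+|\zeta|^2$ is an invariant metric on $N^\times$.

Let $H$ be the horizontal vector with $\omega(H)=1$, defined up to phase, obtained by moving $Z$ orthogonally to itself with $w$ fixed. Then $\eta(H)=0$ and $\zeta(H)=0$.

**Proposition 4.1.** *There is a pattern on $N^\times$ with the following properties.*

1. *All data are invariant, except that $\psi_0$ is a multiple of $\rho$, and $\varphi+y\rho$ is invariant for some $y>0$. Moreover $L\varphi(H)=y$.*
2. *The $\theta_{j\nu}$ are pulled back from $\mathbb P^1$, and all such pullbacks are orthogonal to the $\zeta_i$. Condition (O) holds with $1/(4n)$ in place of $1/(2n)$. Also $\|a_{j\nu}\|\le\epsilon_*/2$, $\ 6\varepsilon_j\le\epsilon_*$, and $a_{j\nu}=0$ for $\nu>2n^2$.*
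3. *Conditions (G) and (H) hold.*
4. *For every $S\ge1$ there is a positive metric on all of $N$ that equals a metric of speed $S$ outside a compact set.*

We do not assert (F). The proof occupies the rest of this section.

### 4.2. The background metric

Let $\|w\|^2=\sum|w_i|^2|Z|^{-2d_i}$. For small $c>0$, the form $\omega+cL\|w\|^2$ is positive definite on $\{\rho\le2\}$. On this set let $p$ be a regularized maximum [De, I.5.18] of $c\|w\|^2$ and $\rho$, chosen to equal $\rho$ for $\rho\ge1$. Extend it by $\rho$.

Then $p\ge0$ is smooth on $N$, and $\Omega:=\omega+Lp\ge0$. The form
$$\beta_*=\omega+\Omega+|\partial p|^2$$
is positive definite on $N$. For $\rho\ge1$ we have $\Omega=\eta$.

The metric depends on a small $\kappa>0$, on ratios $t_2,\dots,t_m\in(0,1]$, and on a large number $T$. Put $y=\kappa^{2/3}$. Choose the following smooth, concave, nondecreasing functions on $[0,\infty)$.

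- The function $k$ equals $3\log(p+12)$ for $p\le T$, and equals a constant $\log K$ for $p\ge T+1$. Thus $K\to\infty$ as $T\to\infty$.
- The function $l_i$ has $l_i(0)=0$ and $l_i'\le1/4$, and equals $-\log(t_2\cdots t_i)$ for $p\ge T$. In particular $l_1=0$.
- The function $U$ has $y\le U'\le3y$. It satisfies $U''\le-y(p+1)^{-2}$ on $[0,T]$, $\ U''\le-y/4$ on $[T,T+2]$, and $U'=y$ from $T+3$ on.

Put $k_i=k+l_i$ and $M_i=e^{k_i(p)}$. Let $X_i$ be the vertical vector in the summand $\mathcal O(d_i)$ whose length in the fibre norm above is $e^{d_ip/2}$. It is defined up to phase. Define $g$ through its dual metric:
$$g^{-1}=H\otimes\bar H+\kappa^{-1}\Big(\xi\otimes\bar\xi+\sum_iM_i^{-1}X_i\otimes\bar X_i\Big).\tag{4.2}$$
For $\rho\ge T+1$ this metric is invariant, and the $M_i$ are constants with $M_1=K$. Setting $M_0=1$ and $t_1=1/K$, we have $M_{j-1}/M_j=t_j$ there for all $j\ge1$.

**Lemma 4.2.** *If $\kappa$ is small enough, depending only on the $d_i$, then the following holds for all $t_2,\dots,t_m$ and all large $T$. The metric $e^{U(p)}g$ is positive on $\{\rho\le T\}$. On $\{\rho\ge T\}$,*
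$$R^g(A)\ge\Big(\frac\eta8-\frac{\Gamma'}K\big(\omega+|\zeta|^2\big)\Big)(A)\,\tilde\tau,\tag{4.3}$$
*where $\Gamma'>0$ depends only on $\kappa$ and the $d_i$.*

*Proof.* The fields $\partial/\partial Z_i$, $\xi$ and $\partial/\partial w_i$ define a holomorphic surjection
$$\mathcal O(1)^2\oplus\mathcal O\oplus\bigoplus_i\mathcal O(d_i)\longrightarrow TN.$$
The metric $g$ is the quotient of an orthogonal sum of metrics on these summands. Indeed, the standard metric on $\mathcal O(1)^2$ contributes $H\otimes\bar H+\xi\otimes\bar\xi$ to (4.2). A constant metric on $\mathcal O$ contributes $(\kappa^{-1}-1)\xi\otimes\bar\xi$. On $\mathcal O(d_i)$ we use $\kappa M_ie^{-d_ip}$ times the standard metric, whose curvature is
$$(d_i-k_i')\Omega+k_i'\omega-k_i''|\partial p|^2\ \ge\ \Theta:=\tfrac12\Omega+k'\omega-k''|\partial p|^2 .$$

Write $v=c_HH+c_\xi\xi+\sum c_iX_i$ for the decomposition of least norm. Then
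$$g(v)=\omega(v)+\kappa|c_\xi|^2+V(v),\qquad V(v):=\kappa\sum M_i|c_i|^2 .$$
In the rest of this proof all forms are evaluated on $A$, and $C,c$ depend only on the $d_i$. Curvature increases on passing to a quotient, so $R^g(A)\ge\omega^2+\Theta V$. Hence
$$Q:=e^{-U}R^{e^Ug}(A)\ \ge\ \omega^2+\Theta V+|U''|\,|\partial p|^2\tau-3y\,\Omega\,\tau.\tag{4.4}$$

For $\rho\ge1$ we have $\Theta\ge\eta/2$. The $X_i$ have bounded $\beta_*$-length, so in this region
$$\eta\le C\kappa^{-1}e^{-k}V,\qquad\tau\le\omega+2\kappa|\zeta|^2+(1+Ce^{-k})V.\tag{4.5}$$
Using $3y\eta\omega\le\frac12\omega^2+\frac92y^2\eta^2$, we obtain
$$3y\eta\tau\le\tfrac12\omega^2+C(y+y^2/\kappa)\,\eta V+Cye^{-k}|\zeta|^2\tau .$$
Now $y+y^2/\kappa\to0$ as $\kappa\to0$. Also $Cye^{-k}<|U''|$ on $[\rho_1,T]$, for some $\rho_1\ge1$ depending only on the $d_i$. So $Q>0$ for $\rho_1\le\rho\le T$.

On the compact set $\{\rho\le\rho_1\}$ we have $\Theta\ge c\beta_*$ and $1\le M_i\le C$. There $\xi$ is a bounded combination of the $X_i$, so minimality gives $|c_\xi|^2\le C\sum|c_i|^2$. Therefore
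$$\tau\le\omega+CV,\qquad\beta_*\le C\omega+CV/\kappa .$$
The second inequality gives $\beta_*^2\le C\omega^2+C\beta_*V/\kappa$. Since $\Omega\le\beta_*$, it follows that
$$3y\Omega\tau\le(\tfrac14+Cy^2)\,\omega^2+C(y+y^2/\kappa)\,\beta_*V.$$
Again $Q>0$ for small $\kappa$.

Finally, for $\rho\ge T$ we have $e^k\ge K/2$, and (4.5) gives $2V\ge\tau-\omega-|\zeta|^2$. Substitute this into $R^g(A)\ge\eta V/2$ and use $\eta\le C\tau/(\kappa K)$. This proves (4.3). ∎

Put $\delta=y/(8n)$. We now **fix** $\kappa$ so small that Lemma 4.2 applies, $y\le1/32$, and $8C_0\kappa\le\delta$. The metric of the pattern will be the invariant metric on $N^\times$ that equals $g$ for $\rho\ge T+1$. We also call it $g$.

### 4.3. The scaffold

Put $F_0=N^\times$, $\sigma_0=1$ and
$$\psi_0=(\Gamma/K)^{1/2}\rho,$$
where $\Gamma>0$ will be chosen later. For $1\le j<m$, let $O_j$ be the set where $w_j\ne0$ and $w_i\ne0$ for some $i>j$. Define invariant functions
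$$\psi_j^0=\sum_{i>j}|w_i|^2|w_j|^{-2d_i/d_j}\quad\text{on }O_j,\qquad\qquad\varphi_*=-m\sum_i\lambda_i^2 .$$
The function $\psi_j^0$ does not depend on $w_1,\dots,w_{j-1}$, and $\partial\psi_j^0/\partial w_j\ne0$ on $O_j$. So $\zeta$ and the forms $\partial\psi_j^0$ defined at a point are linearly independent.

Consider $w\in\mathbb C^m\setminus0$ and put $I=\{i:w_i\ne0\}$. The forms $\partial\psi_j^0$ defined at $w$ are those with $j\in I\setminus\{\max I\}$. Their common kernel in $\mathbb C^m$ is spanned by $\xi$ and the $\partial/\partial w_l$ with $l\notin I$. On this kernel, (4.1) gives
$$L\varphi_*=2m\sum_id_i\lambda_i^2\,\eta\ge2\eta.$$
All the forms involved annihilate $\xi$. Therefore, near the orbit of $w$, adding a large multiple of $\sum|\partial\psi_j^0|^2$ to $L\varphi_*$ gives a form that is at least $\frac32\eta$.

By compactness there are invariant cutoffs $\sigma_j$ supported in $O_j$, and constant multiples $\psi_j$ of $\psi_j^0$, such that
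$$yL\varphi_*+\sum_{j\ge1}\sigma_j^2|\zeta_j|^2\ge\tfrac32y\,\eta.\tag{4.6}$$
Choose closed invariant neighbourhoods $F_j\subset O_j$ of $\operatorname{supp}\sigma_j$, and invariant functions $\alpha_j$ as in Section 3. Cut $\psi_j$ off invariantly outside a neighbourhood of $F_j$. All these choices depend on $w$ alone, and are independent of the $t_i$ and of $\Gamma$.

### 4.4. The layers

The remaining constants include small numbers $r_j$ introduced below. If $m\ge2$, put $t_m=1$. The constants are chosen in the following order, omitting indices that do not occur:
$$(r_{m-1},\varepsilon_{m-1},t_{m-1}),\ \dots,\ (r_2,\varepsilon_2,t_2),\ (r_1,\varepsilon_1),\ \Gamma,\ (r_0,\varepsilon_0),\ T.\tag{4.7}$$
The last choice makes $t_1=1/K$ small.

For a layer $j\ge1$, constants $C$ may depend on $t_{j+1},\dots,t_m$, but **not on $t_1,\dots,t_j$**. For layer $0$ they may depend on $t_2,\dots,t_m$ and $\Gamma$, but not on $K$. They do not depend on $\varepsilon_j$, and dependence on $r_j$ is displayed.

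**Coordinates.** Work over the disc $|z|\le2$ in either affine chart of $\mathbb P^1$. Where $w_l\ne0$, use the local coordinates
$$z,\qquad u=d_l^{-1}\log w_l,\qquad x_i=w_ie^{-d_iu}\quad(i\ne l).$$
Each $x_i$ is defined up to a root of unity. So $|x_i|$, $\bar x_i\,dx_i$ and $du$ are well defined and invariant. On sets where $x$ is bounded, $\beta$ is comparable to $|dz|^2+\sum|dx_i|^2$.

We have $\xi=\partial_u$, and $H$ is a combination of $\partial_z$ and $\partial_u$. Up to phases and positive smooth functions of $x$,
$$X_i=\partial_{x_i}\quad(i\ne l),\qquad X_l=\partial_u-\sum_{i\ne l}d_ix_i\partial_{x_i}.$$

For a layer $j\ge1$, take $l=j$ on $F_j$, put $K_j=M_j$, and use the holomorphic coframe
$$dz,\quad du,\quad M_i^{1/2}dx_i\ \ (i<j);\qquad\qquad M_j^{1/2}dx_i\ \ (i>j).\tag{4.8}$$
We call the two groups the *first block* and the *second block*. For layer $0$, put $K_0=K$ and use the coframes $dz,du,K^{1/2}dx_i$ for all $l$, on invariant sets with $x$ bounded that cover $N^\times$.

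By (4.2), the matrix of $g^{-1}$ in these coframes has the following properties.

- It is independent of $u$, bounded in $C^2$, and uniformly positive definite.
- For $j\ge1$, its off-diagonal block comes only from $X_j$, and is $O(t_j^{1/2})$ in $C^2$.

So the connection matrix, evaluated on $v$, is $O(\beta(v)^{1/2})$. For $j\ge1$ its off-diagonal blocks are $O(t_j^{1/2}\beta(v)^{1/2})$.

**The forms $a_{j\nu}$.** Let $\chi$ be a smooth function that vanishes near $0$ and equals $1$ on $[1,\infty)$. In the coframes above, replace $dx_i$ by the invariant form
$$\chi(|x_i|/r_j)\,\bar x_i\,dx_i/|x_i|.$$
Multiply all the members by $C\varepsilon_j\sigma_j$, and by invariant cutoffs subordinate to the charts whose squares sum to one. This gives at most $2n^2$ forms $a_{j\nu}$. They are $(C\varepsilon_j,C(r_j)\beta)$-bounded. With a suitable constant factor,
$$\sum_\nu|a_{j\nu}|^2\ge\varepsilon_j^2\sigma_j^2\,(32g-CK_j\Delta),\tag{4.9}$$
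where $\Delta$ is the sum, over the charts in use, of those $|dx_i|^2$ with $|x_i|\le r_j$.

We compensate for $\Delta$ by a small potential. Put $\Lambda_r=r^2\sum_i\log(\lambda_i+r^2)$. It tends to $0$ in $C^1$ as $r\to0$. By (4.1),
$$L\Lambda_r+r^2\Big(\sum_id_i\Big)\eta\ \ge\ \sum_i\frac{r^4\varpi_i}{(\lambda_i+r^2)^2}.$$
Where $|x_i|\le r$, we have $\lambda_i\le Cr^2$ and $|dx_i|^2\le C\varpi_i+Cr^2\eta$. Hence $\Delta\le C(L\Lambda_{r_j}+Cr_j^2\eta)$, and the right side is semipositive everywhere.

On $F_j$ we have $K_j\|\zeta_j\|^2\le C$, including when $j=0$. Combine this with (4.9) and (2.1). For small $r_j$, a suitable multiple $\varphi_j=C\Lambda_{r_j}$ then satisfies $L\varphi_j+\delta\beta\ge0$ and
$$\tfrac1{16}\varepsilon_j^{-2}|\zeta_j|^2(A)\sum_\nu|a_{j\nu}|^2(A)\ \ge\ \big(\sigma_j^2|\zeta_j|^2-L\varphi_j-\delta\beta\big)(A)\,\tilde\tau.\tag{4.10}$$
We may take $\varphi_0$ as small in $C^1$ as we wish. Define
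$$\varphi=-y\rho+y\varphi_*+\sum_{j\ge0}\varphi_j.$$

**The forms $b_{j\nu}$.** Let the $\theta_{j\nu}$ be unit forms pulled back from the two charts of $\mathbb P^1$. They are orthogonal to every $\zeta_i$, because $\zeta_i(H)=0$.

For layer $0$ we have $b_{0\nu}=\theta_{0\nu}$. The horizontal lift of $\partial_z$ is $\partial_z+\bar z(1+|z|^2)^{-1}\xi$. Differentiating its orthogonality to vertical fields shows that a pulled-back form $\theta$ satisfies
$$(\nabla_v\theta)(v')=(\nabla^{\mathbb P^1}_v\theta)(v')+\theta(v)\,g(v',\bar\xi).$$
Also $\nabla_{\bar v}\theta$ is computed on $\mathbb P^1$. Since $g(\xi)\le\kappa$, hypotheses (1) and (2) of Lemma 2.1 hold with
$$B=C(r_0)\beta,\qquad P=\omega,\qquad\mu=2\kappa\omega.$$

Now let $j\ge1$. For $i\ge1$, formula (4.2) shows that $M_i\|\zeta_i\|^2$ is bounded in $C^2$ and bounded below on $F_i$, independently of all the ratios. The same holds for $\|\zeta\|^2$, and $\hat\zeta_0=\hat\zeta$. For $i\ge1$, the form $\zeta_i$ involves only the $dx_l$ with $l\ge i$.

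It follows that, for $i<j$, the coefficients of $\hat\zeta_i$ in (4.8) are bounded in $C^2$ on $F_i\cap F_j$. Its coefficients in the second block are $O(t_j^{1/2})$ in $C^2$. On the other hand, $\hat\zeta_j$ lies in the second block. So the inner product of $\hat\zeta_i$ and $\hat\zeta_j$ is $O(t_j^{1/2})$. This gives (O), with $1/(4n)$, for small $t_j$.

The second-block coefficients of $b_{j\nu}$ and of its first covariant derivatives also carry a factor $t_j^{1/2}$. Since $t_jM_j=M_{j-1}$, hypotheses (1) and (2) of Lemma 2.1 hold with
$$B=C(r_j)\beta,\qquad P=C\big(|\zeta|^2+M_{j-1}\beta\big)\ge P_j,\qquad\mu=0.$$

**The errors.** Take $\Psi_j=s\psi_j/\varepsilon_j$ with a constant $s\ge0$, and put $\bar s=\max(1,s)$.

For $j\ge1$ we have $\|\zeta_j\|^2\le C/M_j$ on $F_j$. Since $\psi_j$ depends only on the variables of the second block,
$$|L\psi_j(v)|\le C\min\big(\beta(v),\,g(v)/M_j\big).$$
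Also $P/M_j\le C(t_j\beta+|\zeta|^2/K)$. By (2.1) and the Cauchy–Schwarz inequality, with forms evaluated on $A$,
$$\frac{E_j(A)}\tau\le C\Big(\frac{s^2P}{\varepsilon_j^2M_j}+s\sqrt{\frac{\beta P}{M_j}}+s\varepsilon_j\beta\Big)+C(r_j)\varepsilon_j\beta
\le\bar s^2\Big(C(r_j)\varepsilon_j\beta+\frac C{\varepsilon_j^2}\Big(t_j\beta+\frac{|\zeta|^2}K\Big)\Big).$$
For $j=0$ we have $\|\zeta_0\|^2\le C/K$ and $|L\psi_0(v)|\le CK^{-1/2}\beta(v)$. Hence
$$\frac{E_0(A)}\tau\le\bar s^2\Big(\frac C{\varepsilon_0^2K}+\frac C{\sqrt K}+C(r_0)\varepsilon_0+2\kappa\Big)\beta .$$

Choose the constants in the order (4.7). Then for every $j$,
$$C_0E_j(A)\le\bar s^2\Big(\delta\beta+\frac{\Gamma_j}K|\zeta|^2\Big)(A)\,\tilde\tau,\qquad
2C_0\varepsilon_j^{-2}\|\zeta_j\|^2P_j\le\delta\beta+\frac{\Gamma_j}K|\zeta|^2.\tag{4.11}$$
Here $\Gamma_0=0$, and for $j\ge1$ the constant $\Gamma_j=C\varepsilon_j^{-2}$ is known before $\Gamma$ is chosen. We take
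$$\Gamma=2\Big(\Gamma'+\sum_j\Gamma_j\Big).$$
We also take each $\varepsilon_j$ small enough for part (2) of the proposition, and $K$ so large that $\Gamma'/K\le\delta$.

### 4.5. Proof of Proposition 4.1

Parts (1) and (2) hold by construction. By (4.6),
$$L\varphi+\sum_j\big(\sigma_j^2|\zeta_j|^2-L\varphi_j\big)\ge\frac y2\beta+\frac\Gamma K|\zeta|^2 .$$
Together with (4.10), (4.11) and $L\varphi_j\ge-\delta\beta$, this proves (G) and (H).

We construct the metric in (4) in three stages.

*The core.* On $\{\rho\le T\}$, use the positive metric $e^{U(p)}g$ of Lemma 4.2.

*Starting layer $0$.* On $\{T\le\rho\le T+3\}$, use $e^Wh[\Psi]$, where $\Psi_j=0$ for $j\ge1$ and
$$W=U(\rho)-\chi_0(\rho-T)\varphi_0,\qquad\Psi_0=\varepsilon_0^{-1}(\Gamma/K)^{1/2}\int_T^\rho s_0 .$$
Here $\chi_0$ is a fixed cutoff that rises from $0$ to $1$ within $(0,1)$, and $s_0(\rho)=\chi_0(\rho-T-1)$. Thus the corrugation occurs only where $g$ is invariant.

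For small $r_0$, the derivatives of $\chi_0$ change $LW$ by at most $\delta(\beta+|\zeta|^2)$. The derivative of $s_0$ changes $E_0(A)$ by at most $CK^{-1/2}|\zeta|^2(A)\tau$. Both effects occur only for $\rho\le T+2$.

We have $\eta/8+U'(\omega-\eta)\ge y\beta$. So for large $K$, (4.3), (4.10) and (4.11) bound $R^h(A)/h(A)-LW(A)$ below by the value on $A$ of
$$(y-4\delta)\beta+\Big(|U''|+\frac{s_0^2\Gamma-\Gamma'}K-2\delta\,\mathbf 1_{\{\rho\le T+2\}}\Big)|\zeta|^2 .$$
This form is positive definite. For $\rho\le T+2$ this is because $|U''|\ge y/4>3\delta$. For $\rho\ge T+2$ it is because $s_0=1$.

*Reaching speed $S$.* For $\rho\ge T+3$, let the pair $(s_0,s)$ depend smoothly on $\rho$. Let it move along the segment from $(1,0)$ to $(1,1)$, then along the segment to $(S,S)$, and then stay constant. Continue $\Psi_0$ by the same integral, and redefine $U$ on this region by $U'=ys_0^2$. Put
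$$\Psi_j=s\psi_j/\varepsilon_j\quad(j\ge1),\qquad W=U-s_0^2\varphi_0-s^2\Big(y\varphi_*+\sum_{j\ge1}\varphi_j\Big).$$

First ignore the derivatives of $s_0$ and $s$. By Lemma 2.1, (4.3), (4.6), (4.10) and (4.11), the lower bound for $R^h(A)/h(A)-LW(A)$ is the value on $A$ of
$$\frac\eta8+\frac32s^2y\,\eta+s_0^2\Big(y(\omega-\eta)-2n\delta\beta+\frac\Gamma{2K}|\zeta|^2\Big)\ \ge\ s_0^2\Big(\frac y4\beta+\frac\Gamma{2K}|\zeta|^2\Big).$$
The inequality holds on both segments, since either $s_0=1$ or $s=s_0$.

All other data are now fixed. The ignored terms in $\partial\Psi_j$, $L\Psi_j$ and $LW$ tend to zero uniformly as the path is traversed more slowly. So a slow enough traversal gives a positive metric, and it is eventually a metric of speed $S$. ∎

## 5. Extension to the whole manifold

Let $X$ be as in Theorem A, with $n\ge2$. Let $\Sigma\subset X$ be the rational curve, let $N$ be its normal bundle, and put $Y=X\setminus\Sigma$.

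### 5.1. Comparison with the normal bundle

**Lemma 5.1.** *There is a diffeomorphism from a neighbourhood of the zero section of $N$ onto a neighbourhood of $\Sigma$, carrying the zero section to $\Sigma$, with the following property. If $J$ is the pullback of the complex structure of $X$, then $D_t^*J\to J_N$ in $C^\infty_{\rm loc}(N)$ as $t\downarrow0$.*

*Proof.* Cover $\Sigma$ by two discs whose overlap contains $\{1\le|z|\le2\}$. By the tubular neighbourhood theorem for Stein submanifolds [Fo, §3.3], each disc has a product neighbourhood in $X$. We can choose coordinates so that the transition map $F$ is
$$z'=z^{-1}+O(|w|),\qquad w_i'=z^{-d_i}w_i+\sum_{|I|\ge2}c_{iI}(z)w^I .$$

The coordinate changes $w_i\mapsto w_i+e(z)w^I$ and $w_i'\mapsto w_i'+\tilde e(z')(w')^I$ alter $c_{iI}$ by
$$-z^{-d_i}e(z)+z^{-d\cdot I}\tilde e(1/z).$$
They leave the other coefficients $c_{i'I'}$ with $|I'|\le|I|$ unchanged. If $d\cdot I\le d_i$, every Laurent series has this form. There are finitely many such $I$. By induction on $|I|$, we may therefore assume that $c_{iI}=0$ whenever $d\cdot I\le d_i$.

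Then $D_t^{-1}FD_t$ converges smoothly to the transition map $F_N$ of $N$. Write $F^{-1}F_N=\mathrm{id}+E$, so that $D_t^{-1}ED_t\to0$. Define the identification by the first chart for $|z|\le1$ and by the second for $|z|\ge2$. In between, use $\mathrm{id}+\chi(|z|)E$ in the first chart, where $\chi$ rises from $0$ to $1$.

This map is the identity on the zero section and has invertible differential there, so it is a diffeomorphism nearby. Its conjugates by $D_t$ converge to the identity in both charts. ∎

We use this identification from now on. A *tube* is a set $\{-\infty<\rho<c\}$ with $c\ll0$. The complement of a tube in $Y$ is compact.

### 5.2. Extending a scaffold

**Lemma 5.2.** *Let $\varphi$ be a smooth function on $Y$ whose Levi form has a positive eigenvalue at every point. Suppose that a scaffold on a tube satisfies*
$$L\varphi+\sum_j\sigma_j^2|\zeta_j|^2>0\tag{5.1}$$
*there. Then, after changing $\varphi$ on a compact subset of $Y$, there is a scaffold on $Y$ that satisfies (5.1) everywhere and equals the given scaffold on a smaller tube.*

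*Proof.* We extend the triples one at a time. At stage $j$ we assume the following.

- The triples with index $i<j$ are defined on $Y$, and the others on a tube $\mathcal U$.
- The independence condition holds at every point, for the triples defined there.
- Inequality (5.1) holds on $\mathcal U$.
- The form $\gamma=L\varphi+\sum_{i<j}\sigma_i^2|\zeta_i|^2$ has at least $j+1$ positive eigenvalues on $Y$.

Stage $0$ is the hypothesis and stage $m$ is the conclusion. Let $j<m$, and choose successively smaller tubes $\mathcal U\supset\mathcal U'\supset\mathcal U''$. For $x\in Y\setminus\mathcal U''$ put
$$(\gamma^x,n_x)=\begin{cases}\big(\gamma+\sum_{i>j}\sigma_i^2|\zeta_i|^2,\ n-1\big)&\text{if }x\in\overline{\mathcal U'},\\[2pt](\gamma,\ j+1)&\text{otherwise.}\end{cases}$$
The form $\gamma^x$ has at least $n_x$ positive eigenvalues, and $n_x<n$.

Call a nonzero covector $e$ *good* if $\gamma^x$ is positive on some $n_x$-dimensional subspace of $\ker e$. Good covectors exist, and goodness is an open condition on $e$ and $\gamma^x$. If $e$ is good, then $\gamma^x+M|e|^2$ has at least $n_x+1$ positive eigenvalues for large $M$, locally uniformly.

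*Cubes.* Choose holomorphic coordinates $z_1,\dots,z_n$ centred at $x$ such that every $dz_l$ is good at $x$. Arrange also that $dz_1$ is independent of the $\zeta_i$ with $i\ne j$ and $x\in F_i$. Let
$$Q_x=\{|\operatorname{Re}z_l|<d,\ |\operatorname{Im}z_l|<d\ \text{ for all }l\}.$$
Take $d$ so small that the closed doubled cube $2\overline{Q_x}$ lies in $\mathcal U$ in the first case, and misses $\overline{\mathcal U'}$ in the second. We also require goodness and independence throughout $2\overline{Q_x}$. In the second case, independence concerns only the indices $i<j$.

Finitely many such cubes $Q_1,\dots,Q_k$ cover $Y\setminus\mathcal U''$. Call $\bigcup\partial Q_\alpha$ the *walls*.

*Positivity near the walls.* Let $\chi_\alpha\ge0$ be supported in $2Q_\alpha$ and equal to $1$ near $\overline{Q_\alpha}$. Put
$$u=\epsilon\sum_\alpha\sum_\ell\chi_\alpha\sqrt{\ell^2+r^2},$$
where $\ell$ runs over the functions $\pm\operatorname{Re}z_l-d$ and $\pm\operatorname{Im}z_l-d$ that define the faces of $Q_\alpha$. For a fixed metric $g_0$ and $0<r\le1$,
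$$Lu\ge-C\epsilon g_0+\epsilon\sum_{\alpha,\ell}\chi_\alpha\frac{r^2|\partial\ell|^2}{(\ell^2+r^2)^{3/2}},$$
with $C$ independent of $r$.

Fix $\epsilon$ so small that subtracting $C\epsilon g_0$ preserves goodness on the doubled cubes, and preserves (5.1) on their intersections with $\overline{\mathcal U''}$. On a face, the coefficient of the corresponding $|\partial\ell|^2$ is $\epsilon/r$. So for small $r$, the form $\gamma^x+Lu$ has at least $n_x+1$ positive eigenvalues near the boundary of each chosen cube $Q_x$. Let $\mathcal W$ be the resulting neighbourhood of the walls, and replace $\varphi$ by $\varphi+u$.

*The new triple.* The open sets
$$Y\setminus\bigcup_\alpha\overline{Q_\alpha}\qquad\text{and}\qquad Q_\alpha\setminus\bigcup_{\alpha'<\alpha}\overline{Q_{\alpha'}}\quad(1\le\alpha\le k)$$
are disjoint and cover the complement of the walls. The first lies in $\mathcal U''$, and there we keep the old $j$-th triple. On each of the others, take $\psi_j=M\operatorname{Re}z_1$ with $M$ large, take $\sigma_j=1$, and let $F_j$ be the whole set.

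Now cut off $\sigma_j$ inside $\mathcal W$ so that it vanishes near the walls. Remove a smaller open neighbourhood of the walls from $F_j$, and cut off $\psi_j$ in a still smaller one. This gives a smooth triple on $Y$. Restrict the triples with $i>j$ to $\mathcal U'$. Independence holds by construction.

At each point, either the full form in (5.1), taken before this restriction, is positive definite, or $L\varphi+\sum_{i\le j}\sigma_i^2|\zeta_i|^2$ has at least $j+2$ positive eigenvalues. The first alternative holds on $\mathcal U'$. It also implies the second, because removing $m-1-j$ terms of rank at most one leaves at least $j+2$ positive eigenvalues. We have reached stage $j+1$, with the tube $\mathcal U'$. ∎

### 5.3. Extending the pattern

Transfer the pattern of Proposition 4.1 to a tube in $Y$ as follows. Keep the functions, the sets $F_j$ and the constants. Replace $g$ by its $J$-Hermitian part, and replace $a_{j\nu}$ and $\theta_{j\nu}$ by their $(1,0)$-parts for $J$. Compute $\zeta_j$, $b_{j\nu}$ and all Levi forms using $J$. The $\theta_{j\nu}$ still lie in a single line bundle, whose local generator we call $\theta$.

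By Lemma 5.1, the transferred data converge to the original data as $\rho\to-\infty$, in every invariant $C^k$ norm. So on a small tube they form a pattern satisfying (G) and (H), and $L\varphi$ has a positive eigenvalue there. The bound in (O) holds for $\theta$ at every point of this tube.

**Proposition 5.3.** *There is a pattern on $Y$ that satisfies the hypotheses of Lemma 3.1 and equals the transferred pattern near $\Sigma$.*

*Proof.* *The function $\varphi$.* Since $\varphi+y\rho$ is bounded, the tube contains a shell $\{\rho_2\le\rho\le\rho_3\}$ with $\varphi>c+2$ on its inner boundary and $\varphi<c-2$ on its outer boundary, for some $c$.

Choose a Hermitian metric $g_0$ on $X$ with $\operatorname{tr}_{g_0}L\varphi>0$ on the shell. This is possible at each point, and the condition is convex in $g_0^{-1}$. Solve the Dirichlet problem $\operatorname{tr}_{g_0}Lf=1$ on $X\setminus\{\rho<\rho_2\}$, with zero boundary values.

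For small $\epsilon>0$, replace $\varphi$ on the shell by a regularized maximum of $\varphi$ and $c+\epsilon f$, and extend it by $c+\epsilon f$. The result is strictly subharmonic on $X\setminus\{\rho<\rho_2\}$. Its Levi form therefore has a positive eigenvalue everywhere on $Y$.

*The scaffold.* Apply Lemma 5.2, and extend the functions $\alpha_j$. Choose $\rho_4$ so that nothing has changed on $\{\rho\le\rho_4+6\}$. Let $Y_1$ be the compact set $X\setminus\{\rho<\rho_4\}$. Below, conditions such as $\rho\ge\rho_4+3$ include all points outside the tube.

*The metric.* Each $x\in Y_1$ has a neighbourhood that meets only those $F_j$ containing $x$, and on which the corresponding $\zeta_j$ extend to a coframe. If $\rho(x)\le\rho_4+5$, include $\theta$ in the coframe, which is possible by (O). Otherwise choose the neighbourhood to miss $\{\rho\le\rho_4+4\}$.

For $t>0$, declare this coframe orthogonal, with $\|\zeta_j\|=t^{j+1}$ and with the other members of length one. Patch finitely many of these dual metrics by a fixed partition of unity, and call the result $G_t$.

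Then $G_t\ge G_0$. The semipositive form $G_0$ is nowhere zero, because each coframe contains at most $n-1$ of the $\zeta_j$. Also $G_0(\theta)>0$ for $\rho\le\rho_4+4$. At each $x$, the $\zeta_j$ with $x\in F_j$ are $G_t$-orthogonal and have lengths $t^{j+1}$. For any fixed form $e$, the inner product of $e$ with such a $\zeta_j$ is $O(t^{2j+2})$.

Cover $\{\rho\ge\rho_4+1\}$ by finitely many small open sets $V_\alpha\subset Y_1$. Choose them so that the tangent bundle is trivial on $V_\alpha$, and so that there is a form $\theta_\alpha$ with $G_0(\theta_\alpha)>0$ on $\overline{V_\alpha}$. Take $\theta_\alpha=\theta$ if $V_\alpha$ meets $\{\rho\le\rho_4+3\}$. Since $X$ has real dimension $2n$, we may refine the cover so that it is a union of $2n+1$ families of pairwise disjoint sets.

As $t\to0$, condition (O) holds for $G_t$, the $\zeta_j$ and the $\theta_\alpha$. Moreover the ratios
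$$\|\zeta_j\|^2/\|\theta_\alpha\|^2\ \ \text{on }F_j\cap V_\alpha,\qquad\|\zeta_j\|^2/\|\zeta_i\|^2\ \ \text{on }F_i\cap F_j\quad(i<j)\tag{5.2}$$
tend to zero uniformly.

Define the new dual metric to be the old one for $\rho\le\rho_4+2$, to be $G_t$ for $\rho\ge\rho_4+3$, and to be a smooth convex combination in between. Condition (O) is preserved by convex combinations of dual metrics, by the Cauchy–Schwarz inequality.

The form $\|\zeta_j\|^2P_j$ is a sum of fixed semipositive forms multiplied by the ratios (5.2). For small $t$, these ratios are no larger for the new metric than for the old one. So (G) persists on $\{\rho\le\rho_4+3\}$, possibly with a smaller constant. On the remaining compact set, (G) follows from (5.1) for small $t$. Fix such a $t$.

*The forms $a_{j\nu}$.* Cut off the old forms $a_{j\nu}$ within $\{\rho_4+1<\rho<\rho_4+2\}$. Choose unitary coframes $e_{\alpha1},\dots,e_{\alpha n}$ on $V_\alpha$. Choose $\chi_\alpha\in C_c^\infty(V_\alpha)$ with $\sum\chi_\alpha^2\le1$, with equality on $\{\rho\ge\rho_4+1\}$. Add to layer $j$ the forms
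$$\sqrt{32}\,\varepsilon_j\sigma_j\chi_\alpha e_{\alpha l},$$
each accompanied by $\theta_\alpha$. Forms supported in disjoint sets $V_\alpha$ can share an index $\nu$. So $n(2n+1)$ unused indices suffice, and these are available because $q=5n^2$.

On $\{\rho\le\rho_4+1\}$, the new forms only increase the left side of (H). Elsewhere (F) and (G) hold, so (H) holds there too. The bounds required in Lemma 3.1, including the bound on the curvature of $g$, follow from the compactness of $Y_1$ and the convergence to invariant data near $\Sigma$. ∎

## 6. Proofs of the main results

**Proof of Theorem A.** If $n=1$ then $X=\mathbb P^1$, so assume $n\ge2$. By Proposition 5.3 and Lemma 3.1, there is $S\ge1$ such that every metric of speed $S$ on $Y$ is positive. By Proposition 4.1, there is a positive metric $h_N$ on $N$ that is a metric of speed $S$ on $\{\rho\ge\rho_5\}$, for some $\rho_5$.

A dilation changes $\varphi$ and $\psi_0$ by constants and preserves the rest of the model pattern. So for $t>0$, the metric $(D_t)_*h_N$ is a metric of speed $S$ on $\{\rho\ge\rho_5+2\log t\}$. Let $h_t$ be the metric of speed $S$ on $Y$ with the same multiplicative constant and the same phase constants. It is positive.

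By Lemma 5.1, as $t\downarrow0$ we have smooth convergence
$$D_t^*J\to J_N\ \text{ on }\{\rho\le\rho_5+1\},\qquad D_t^*h_t\to h_N\ \text{ on }\{\rho_5\le\rho\le\rho_5+1\}.$$
On the latter shell, use a fixed cutoff to pass from the $D_t^*J$-Hermitian part of $h_N$ to $D_t^*h_t$. The resulting metrics converge smoothly to $h_N$ on the compact set $\{\rho\le\rho_5+1\}$, which includes the zero section.

Chern curvature depends continuously on the complex structure and the metric in the smooth topology. So these metrics are positive for small $t$. Push one of them forward by $D_t$ and extend it by $h_t$. This is a smooth positive Hermitian metric on $X$. ∎

**Proof of Theorem B.** Let $X$ be projective and rationally connected, with $n\ge2$.

If $n\ge3$, there is an embedding $f:\mathbb P^1\to X$ with $f^*TX$ ample [Ko, II.3.14 and IV.3.9]. Its normal bundle is a quotient of an ample bundle, hence ample. If $n=2$, then $X$ is an iterated blow-up of $\mathbb P^2$ or of a Hirzebruch surface. A general line, or a general section of positive self-intersection, avoids the centres and gives the required curve. In both cases Theorem A applies.

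Conversely, let $X$ be compact Kähler and let $h$ be a Hermitian metric with $\mathrm{RBC}>0$. At a point, regard $R^h$ as a bilinear function $R(A,A')$ on the compact convex set of semipositive Hermitian tensors of trace one. Since $R(A',A')>0$, the minimax theorem gives
$$\max_A\min_{A'}R(A,A')=\min_{A'}\max_AR(A,A')>0.$$
So there is a positive definite $A$ for which $R(A,\cdot)$ is positive definite. This condition on $A$ is open and convex. A partition of unity therefore gives a Hermitian metric $g_0$ such that the mean curvature $\operatorname{tr}_{g_0}R^h$ is positive definite everywhere. By [Ya, Corollary 1.5], a compact Kähler manifold with such a pair of metrics is projective and rationally connected. ∎

**Proof of Corollary C.**

1. Fano manifolds are rationally connected [Ca, KMM]. Smooth cubic threefolds are Fano and irrational [CG].
2. A compact Kähler manifold with $\mathrm{HSC}>0$ is projective and rationally connected [Ya]. Rational connectedness is a birational invariant.
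3. The twistor space of an anti-self-dual four-manifold $M$ is a complex threefold. It is an $S^2$-bundle over $M$ whose fibres are rational curves with normal bundle $\mathcal O(1)^2$ [AHS]. So Theorem A applies, and the twistor space has the same fundamental group as $M$. Every finitely presented group is the fundamental group of a closed oriented four-manifold $M_0$. By Taubes [Ta], $M_0\#k\overline{\mathbb{CP}}{}^2$ carries an anti-self-dual metric for large $k$. ∎
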